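# Posterior Comparison for Symmetry Breaking in Non-Abelian Ferromagnets

Claude

*Autonomous unpublished manuscript*

## Abstract

Proving that a ferromagnet orders at low temperature is a basic task in statistical mechanics. When the spins lie in a non-abelian group, the usual correlation inequalities are unavailable, and existing proofs rely on the regular structure of the lattice. We prove a correlation inequality for spins in any compact irreducible matrix group, on any finite graph and with any nonnegative couplings. It states that the correlations of the ferromagnet are at least those of Gaussian group synchronization, that is, of the corresponding model on the Nishimori line. This supplies the step from disordered to pure models that Garban and Spencer could take only for the XY model. As a consequence, the ferromagnet orders whenever the second moment method over paths proves percolation at edge probabilities $J_e/(1+J_e)$. The bound is uniform over groups and its constant is optimal. We deduce symmetry breaking for the $SU(m)$, $SO(n)$ and $O(4)$ models on every graph with exponential intersection tails, and on every supercritical percolation cluster in three or more dimensions.

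## 1 Introduction

Mermin and Wagner (1966) showed that short-range systems cannot break a continuous symmetry in two dimensions. Ten years later, Fröhlich, Simon and Spencer (1976) proved that they can do so in three. One expects this order to survive when the couplings are made unequal, when bonds are deleted at random, or when the lattice is replaced by another well-connected graph. For non-abelian symmetry groups such statements have been hard to prove, since it is not even known that strengthening a bond increases correlations. We give a general solution for group-valued spins by comparing the ferromagnet with a Bayesian estimation problem.

Proofs of continuous symmetry breaking have mainly followed three routes. The first is reflection positivity, which gives excellent constants but requires exact reflection symmetries (Fröhlich et al., 1976; Biskup, 2009). The second is special to abelian groups. It uses duality (Fröhlich and Spencer, 1982; Kennedy and King, 1986) and transfers order between graphs by the inequality of Ginibre (1970), which fails for sphere-valued spins with three or more components (Sylvester, 1980). The third is the multiscale expansion that Balaban (1995) developed for $N$-vector models on the cubic lattice.

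To fix notation, let $G$ be a closed subgroup of $O(n)$. Let $\mathcal A$ be its real linear span, with dimension $D$ and inner product $\langle A,B\rangle=n^{-1}\operatorname{tr}(A^\top B)$. On a finite graph $(V,E)$ with couplings $J_e\ge0$, the ferromagnet, or principal chiral model, is the law of $h\in G^V$ with density

$$
\frac1{Z_J}\exp\Big\{D\sum_{e=uv\in E}J_e\,\langle h_u,h_v\rangle\Big\} \tag{1}
$$

with respect to Haar measure. We write $\mathbb E_J$ for its expectation and $c_J(x,y)=\mathbb E_J\langle h_x,h_y\rangle$ for its two-point function.

The link with estimation has been used before. Abbe et al. (2018) showed that group elements on $\mathbb Z^3$ can be partly recovered from noisy observations of their ratios along edges. Their estimator averages over the unpredictable paths of Benjamini, Pemantle and Peres (1998). Garban and Spencer (2022) turned this into a proof of long-range order for models with the quenched disorder of Nishimori (1981), for abelian and non-abelian groups alike. For the XY model, as Fröhlich observed, the disorder can then be removed by an inequality of Messager, Miracle-Solé and Pfister (1978). Order for the XY model has since been proved on percolation clusters and Poisson–Voronoi graphs (Dario and Garban, 2023), and asymptotically on random geometric graphs (Disertori and Mihailescu, 2026). For non-abelian groups no way of removing the disorder was available. To our knowledge it has remained open, for example, whether the $SU(2)$ or $SU(3)$ ferromagnet orders on a supercritical percolation cluster.

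We close this gap. Let $q_J(x,y)$ be the disorder-averaged two-point function on the Gaussian Nishimori line. For every probability measure $\nu$ on self-avoiding paths from $x$ to $y$, we prove

$$
c_J(x,y)\ \ge\ q_J(x,y)\ \ge\ \Big\{\iint\prod_{e\in\gamma\cap\gamma'}\big(1+J_e^{-1}\big)\,\nu(d\gamma)\,\nu(d\gamma')\Big\}^{-1}. \tag{2}
$$

The first inequality is the main contribution. The second adapts the estimator of Abbe et al. (2018), with a moment calculation that removes all dependence on the group.

Section 2 introduces the auxiliary experiment behind (2) and states both inequalities. Section 3 passes to infinite graphs, and Section 4 treats four classes of graphs. Section 5 describes extensions and what the method does not cover, and Section 6 concludes. All proofs are collected in Appendix A.

## 2 The Two-Replica Experiment

The idea has two steps. First, we write a ferromagnetic configuration as the ratio of two coupled signals, and observe the sum of their edge variables in Gaussian noise. The two signals are independent given this observation. Second, the observer can therefore simulate one signal and subtract it, which leaves an ordinary noisy observation of the other. The ferromagnet thus corresponds to a more informative experiment than synchronization does.

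### 2.1 Definition

**Assumption 1.** The group $G\neq\{I\}$ acts irreducibly on $\mathbb R^n$.

**Assumption 2.** All couplings are finite and nonnegative. Parallel edges are allowed, and each edge has an arbitrary fixed orientation.

Unitary groups are included by regarding complex matrices as real ones. The table lists some examples.

| $G$ | $D$ | Edge term in (1) |
|---|---|---|
| $\{\pm1\}$, the Ising model | $1$ | $J h_uh_v$ |
| $SO(2)$, the XY model | $2$ | $2J\cos(\varphi_u-\varphi_v)$ |
| $SU(2)\cong\mathbb S^3$, the $O(4)$ model | $4$ | $4J\,s_u\cdot s_v$ |
| $SO(n)$, $n\ge3$ | $n^2$ | $nJ\operatorname{tr}(h_u^\top h_v)$ |
| $SU(m)$, $m\ge3$ | $2m^2$ | $2mJ\operatorname{Re}\operatorname{tr}(h_u^*h_v)$ |

The construction itself needs no group. Let $\mu$ be a probability measure on a compact metric space, and let $\Phi$ be a continuous map from that space to a Euclidean space. Draw $(s,s')$ from the law proportional to

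$$
e^{\langle\Phi(s),\Phi(s')\rangle}\,\mu(ds)\,\mu(ds'). \tag{3}
$$

With $Z$ an independent standard Gaussian vector, set

$$
Y=\Phi(s)+Z,\qquad X=\Phi(s)+\Phi(s')+Z .
$$

Thus $Y$ is the usual Gaussian observation of $s$. We call $X$ the *two-replica experiment*.

**Theorem 1.** *Given $X$, the signals $s$ and $s'$ are independent and identically distributed. For every bounded measurable $F$ with values in a separable Hilbert space,*

$$
\mathbb E\langle F(s),F(s')\rangle=\mathbb E\big|\mathbb E[F(s)\mid X]\big|^2\ \ge\ \mathbb E\big|\mathbb E[F(s)\mid Y]\big|^2. \tag{4}
$$

The equality is the Hubbard–Stratonovich transformation (Hubbard, 1959). That two annealed replicas form a ferromagnet is familiar from replica calculations, and Nishimori (2026) gives a recent instance for Ising spins. The point we add is that $Y$ is a garbling of $X$ in the sense of Blackwell (1953).

### 2.2 A simple example

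Take a single edge $xy$ with Ising spins, and let $Z$ be a standard normal variable. Then (2) reads

$$
\tanh J\ \ge\ \mathbb E\tanh\big(J+\sqrt J\,Z\big)\ \ge\ \frac{J}{1+J}.
$$

All three terms equal $J+O(J^2)$ as $J\to0$. This holds for every $G$, because Lemma 1 of the appendix gives $c_J(x,y)=J+O(J^2)$ on a single edge. Both constants in (2) are therefore optimal for every group. One cannot replace $q_J$ by $q_{(1+\varepsilon)J}$, nor $J_e^{-1}$ by $(1-\varepsilon)J_e^{-1}$.

### 2.3 Comparison with the Nishimori line

Let $Z_e$, $e\in E$, be independent standard Gaussian vectors in $\mathcal A$. The model on the Gaussian Nishimori line has density proportional to

$$
\exp\Big\{\sum_{e=(u,v)}\big\langle DJ_e\,I+\sqrt{DJ_e}\,Z_e,\ h_uh_v^{-1}\big\rangle\Big\}. \tag{5}
$$

Setting $Z_e=0$ recovers (1). For a function $f$ on $G^V$, let $q_J(f)$ be the expectation of $f$ under (5), averaged over the disorder. Let $q_J(x,y)$ be its value for $f(h)=\langle h_x,h_y\rangle$.

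A continuous real function $f$ on the group $G^V$ is *positive definite* if $f(g^{-1}g')$ is a symmetric positive semidefinite kernel in $(g,g')$. The functions $\langle h_x,h_y\rangle$ are positive definite, and so are their products.

**Theorem 2.** *Let $f$ be positive definite, and suppose that $J'_e\ge J_e$ for all $e$. Then*

$$
\mathbb E_{J'}[f]\ \ge\ q_{J'}(f)\ \ge\ q_J(f)\ \ge\ 0 .
$$

The last two inequalities are the known Griffiths inequalities on the Nishimori line; see Morita, Nishimori and Contucci (2004) for Ising spins. Together with the first, they give the pure correlations a lower bound that is monotone in the couplings. Once this bound has been verified on a subgraph, no additional ferromagnetic bonds can destroy it.

### 2.4 Choosing the paths

Let $\nu$ be a probability measure on self-avoiding paths that use only edges with $J_e>0$. Define its energy by

$$
\mathcal E_J(\nu)=\iint\prod_{e\in\gamma\cap\gamma'}\big(1+J_e^{-1}\big)\,\nu(d\gamma)\,\nu(d\gamma'),
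$$

where $\gamma\cap\gamma'$ is the set of edges that the two paths share, in either direction.

**Theorem 3.** *If $\nu$ is supported on paths from $x$ to $y$, then $c_J(x,y)\ge q_J(x,y)\ge1/\mathcal E_J(\nu)$.*

The quantity $1/\mathcal E_J(\nu)$ is exactly the classical second moment bound on the probability that $x$ and $y$ are connected in percolation with edge probabilities $J_e/(1+J_e)$ (Cox and Durrett, 1983; Lyons, 1990). Path measures built for percolation can therefore be reused without change.

Following Benjamini et al. (1998), say that $\nu$ has *exponential intersection tails* with constants $C<\infty$ and $\theta\in(0,1)$ if

$$
(\nu\otimes\nu)\{|\gamma\cap\gamma'|\ge k\}\le C\theta^k,\qquad k\ge1. \tag{6}
$$

Suppose also that $J_e\ge J>\theta/(1-\theta)$ on every edge used by $\nu$. Apply the identity $t^N=1+(t-1)\sum_{k=1}^Nt^{k-1}$ with $t=1+1/J$ and $N=|\gamma\cap\gamma'|$. This gives

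$$
\mathcal E_J(\nu)\le1+\frac{C\theta}{(1-\theta)J-\theta}. \tag{7}
$$

## 3 Infinite-Volume Results

Now let the graph be infinite and locally finite. For a finite set $\Lambda\ni x$, let $m_\Lambda(x)$ be the expectation of $\langle h_x,I\rangle$ when all spins outside $\Lambda$ are fixed at $I$.

Let $\operatorname{Cap}_J(x,\Lambda)$ be the supremum of $1/\mathcal E_J(\nu)$ over measures on paths from $x$ stopped on first leaving $\Lambda$, or zero if there are no such paths. Stopping paths earlier cannot raise the energy, so this quantity decreases as $\Lambda$ grows. Put

$$
\operatorname{Cap}_J(x)=\inf_\Lambda\operatorname{Cap}_J(x,\Lambda).
$$

This capacity is nondecreasing in the couplings and does not depend on $G$.

**Theorem 4.** *For every finite $\Lambda\ni x$, we have $m_\Lambda(x)\ge\operatorname{Cap}_J(x)$. If $\operatorname{Cap}_J(x)>0$, there is a Gibbs measure that is not invariant under left multiplication of all spins by $G$.*

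**Corollary 1.** *Suppose that a measure $\nu$ on infinite self-avoiding paths from $x$ satisfies (6), and that $J_e\ge J>\theta/(1-\theta)$ on the edges it uses. Then, for every finite $\Lambda\ni x$,*

$$
m_\Lambda(x)\ \ge\ \Big\{1+\frac{C\theta}{(1-\theta)J-\theta}\Big\}^{-1}.
$$

*When $C=1$, the right side equals $1-\theta/\{(1-\theta)J\}$.*

The bound approaches one at rate $1/J$, as spin-wave theory predicts for connected groups.

## 4 Case Studies

In each case below, couplings on edges that are not mentioned are arbitrary nonnegative numbers. No constant depends on $G$.

### 4.1 Case Study 1: Trees and Cayley graphs

Suppose that the graph contains a tree, rooted at $x$, in which every vertex has $b\ge2$ children, and that $J_e\ge J$ on this tree. The uniform measure on rays satisfies (6) with $C=1$ and $\theta=1/b$. Hence, for $J>1/(b-1)$,

$$
m_\Lambda(x)\ge1-\frac1{(b-1)J}.
$$

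On the tree itself, the exact Ising threshold is $\tanh J=1/b$ (Lyons, 1989). Our threshold is thus asymptotically sharp as $b\to\infty$.

More generally, a tree with branching number $b>1$ carries, for each $p>1/b$, a measure on rays with $\iint p^{-|\gamma\cap\gamma'|}\,d\nu\,d\nu<\infty$ (Lyons, 1990). A Cayley graph with exponential growth rate $b$ contains a tree with branching number $b$ (Lyons, 1995). On such a graph the symmetry is therefore broken as soon as $\inf_eJ_e>1/(b-1)$.

### 4.2 Case Study 2: An explicit bound in four or more dimensions

Consider two independent walks from the origin of $\mathbb Z^d$, each taking steps uniformly from $\{e_1,\dots,e_d\}$. Let $\theta_d$ be the probability that they ever meet again. Then $\theta_d<1$ for $d\ge4$, and $\theta_d\to0$ as $d\to\infty$ (Cox and Durrett, 1983).

**Proposition 1.** *Let $d\ge4$, and suppose that $J_e\ge J>1/\{(1-\theta_d)d\}$ on the nearest-neighbour edges of $\mathbb Z^d$. Then, for every finite $\Lambda\ni x$,*

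$$
m_\Lambda(x)\ge1-\frac1{(1-\theta_d)\,d\,J}.
$$

For the homogeneous $O(4)$ model, reflection positivity proves order above a threshold asymptotic to $1/(2d)$ (Fröhlich et al., 1976). Proposition 1 allows unequal couplings and all groups at the cost of a factor of about two.

### 4.3 Case Study 3: Long-range order with free boundary conditions

Order can also be seen in the two-point function, without fixing any spins.

**Theorem 5.** *For $d\ge3$ there is $C_d<\infty$ with the following property. Let $x,y\in\mathbb Z^d$. Suppose that a finite graph contains the lattice box $\{z:|z-x|_\infty\le2|x-y|_\infty\}$, and that $J_e\ge J>0$ on the nearest-neighbour edges of this box. Then*

$$
c_J(x,y)\ge1-C_d/J .
$$

### 4.4 Case Study 4: Supercritical percolation clusters

Finally, we allow bonds to be missing, at any density for which an infinite cluster survives.

**Theorem 6.** *Let $d\ge3$, and consider bond percolation on $\mathbb Z^d$ with parameter $p>p_c(\mathbb Z^d)$. There is $J_0=J_0(d,p)<\infty$ such that the following holds almost surely. For every $G$, all couplings with $J_e\ge J_0$ on the open edges, and every $x$ in the infinite cluster,*

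$$
\inf_{\Lambda\ni x}m_\Lambda(x)>0 .
$$

Dario and Garban (2023) proved order on these clusters for the XY model, using the inequalities of Ginibre and Wells. We use the same standard block construction, with Theorem 4 in place of those inequalities.

## 5 Relaxations and Extensions

### 5.1 Further interactions

Let $\rho$ be a finite-dimensional orthogonal representation of $G^V$, and add a term $\langle w,\rho(h)w\rangle$ to the exponent in (1). Examples are nonnegative combinations of products of terms $\operatorname{tr}\sigma(h_uh_v^{-1})$, where $\sigma$ ranges over orthogonal representations of $G$.

Theorems 2 and 3 remain true for the modified ferromagnet, with $q_J$ unchanged. In the proof of Theorem 2, one appends $\rho(g)w$ to $\Phi(g)$. Discarding the extra coordinates of $Y$ can only decrease the right side of (4).

### 5.2 Priors without symmetry

Let $\pi$ be a compactly supported prior on a Euclidean space. Among couplings of $\pi$ with itself, consider the one that minimizes $\tfrac12\mathbb E|s-s'|^2$ plus the mutual information between $s$ and $s'$. It has the form (3) with $\Phi(s)=s$ (Feydy et al., 2019). Theorem 1 then bounds the Bayes risk below by an entropic transport cost:

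$$
\mathbb E\big|s-\mathbb E[s\mid s+Z]\big|^2\ \ge\ \tfrac12\,\mathbb E|s-s'|^2 .
$$

### 5.3 What is not covered

The inequality of Messager et al. (1978) holds for each realization of the disorder. Ours holds on average, and for Gaussian disorder rather than the group-valued disorder of Garban and Spencer (2022). Theorem 3 shows that this is enough for their path method.

We also need the spin space to be a group. Among spheres, this covers $\mathbb S^0$, $\mathbb S^1$ and $\mathbb S^3$, but not the Heisenberg model on $\mathbb S^2$.

## 6 Discussion

A ferromagnet on a compact group is at least as ordered as the posterior distribution of the matching synchronization problem. Any estimator for that problem therefore certifies order in the ferromagnet, and a simple path average already suffices on a wide class of graphs. In the other direction, every upper bound on $c_J$ limits what any synchronization method can recover.

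Two questions remain. We have not shown that $c_J$ is itself monotone in the couplings, only that it has a monotone lower bound. We also do not know whether the path energy can be replaced by a uniform bound on effective resistances. By Theorem 2, it would suffice to prove this for synchronization.

## References

Abbe, E., Massoulié, L., Montanari, A., Sly, A. and Srivastava, N. (2018). Group synchronization on grids. *Math. Stat. Learn.* 1.

Aizenman, M., Kesten, H. and Newman, C. M. (1987). Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. *Comm. Math. Phys.* 111.

Antal, P. and Pisztora, A. (1996). On the chemical distance for supercritical Bernoulli percolation. *Ann. Probab.* 24.

Balaban, T. (1995). A low temperature expansion for classical $N$-vector models. I. *Comm. Math. Phys.* 167.

Benjamini, I., Pemantle, R. and Peres, Y. (1998). Unpredictable paths and percolation. *Ann. Probab.* 26.

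Biskup, M. (2009). Reflection positivity and phase transitions in lattice spin models. *Lecture Notes in Math.* 1970.

Blackwell, D. (1953). Equivalent comparisons of experiments. *Ann. Math. Statist.* 24.

Cox, J. T. and Durrett, R. (1983). Oriented percolation in dimensions $d\ge4$: bounds and asymptotic formulas. *Math. Proc. Cambridge Philos. Soc.* 93.

Dario, P. and Garban, C. (2023). Phase transitions for the XY model in non-uniformly elliptic and Poisson–Voronoi environments. arXiv:2311.16546.

Disertori, M. and Mihailescu, M. (2026). Asymptotic long-range order for the XY-model on random geometric graphs. arXiv:2609.02618.

Feydy, J., Séjourné, T., Vialard, F.-X., Amari, S., Trouvé, A. and Peyré, G. (2019). Interpolating between optimal transport and MMD using Sinkhorn divergences. *AISTATS*.

Fröhlich, J., Simon, B. and Spencer, T. (1976). Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* 50.

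Fröhlich, J. and Spencer, T. (1982). Massless phases and symmetry restoration in abelian gauge theories and spin systems. *Comm. Math. Phys.* 83.

Garban, C. and Spencer, T. (2022). Continuous symmetry breaking along the Nishimori line. *J. Math. Phys.* 63.

Ginibre, J. (1970). General formulation of Griffiths' inequalities. *Comm. Math. Phys.* 16.

Hubbard, J. (1959). Calculation of partition functions. *Phys. Rev. Lett.* 3.

Kennedy, T. and King, C. (1986). Spontaneous symmetry breakdown in the abelian Higgs model. *Comm. Math. Phys.* 104.

Lyons, R. (1989). The Ising model and percolation on trees and tree-like graphs. *Comm. Math. Phys.* 125.

Lyons, R. (1990). Random walks and percolation on trees. *Ann. Probab.* 18.

Lyons, R. (1995). Random walks and the growth of groups. *C. R. Acad. Sci. Paris* 320.

Mermin, N. D. and Wagner, H. (1966). Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models. *Phys. Rev. Lett.* 17.

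Messager, A., Miracle-Solé, S. and Pfister, C. (1978). Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. *Comm. Math. Phys.* 58.

Morita, S., Nishimori, H. and Contucci, P. (2004). Griffiths inequalities for the Gaussian spin glass. *J. Phys. A* 37.

Nishimori, H. (1981). Internal energy, specific heat and correlation function of the bond-random Ising model. *Prog. Theor. Phys.* 66.

Nishimori, H. (2026). Exact mapping of a spin glass with correlated disorder to the pure Ising model. arXiv:2602.22657.

Sylvester, G. S. (1980). The Ginibre inequality. *Comm. Math. Phys.* 73.

## Appendix A: Proofs

**Proof of Theorem 1.** With respect to $\mu\otimes\mu\otimes dx$, the triple $(s,s',X)$ has density proportional to

$$
\exp\Big\{\langle\Phi(s),\Phi(s')\rangle-\tfrac12\big|x-\Phi(s)-\Phi(s')\big|^2\Big\}=e^{-|x|^2/2}\,\ell(x,s)\,\ell(x,s'),
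$$

where $\ell(x,s)=\exp\{\langle x,\Phi(s)\rangle-|\Phi(s)|^2/2\}$. Hence $s$ and $s'$ are independent and identically distributed given $X$. This proves the equality in (4), and it also gives

$$
\mathbb E[F(s)\mid X,s']=\mathbb E[F(s)\mid X].
$$

Since $Y=X-\Phi(s')$ is a function of $(X,s')$, the tower property yields

$$
\mathbb E[F(s)\mid Y]=\mathbb E\big[\,\mathbb E[F(s)\mid X]\,\big|\,Y\big].
$$

The inequality in (4) now follows from Jensen's inequality. ∎

**Proof of Theorem 2.** Let $\mu$ be Haar measure on $G^V$, and put

$$
\Phi(g)=\big(\sqrt{DJ_e}\,g_ug_v^{-1}\big)_{e=(u,v)}\in\mathcal A^E .
$$

For $g,g'\in G^V$, define $h_u=g_u^{-1}g'_u$. Cyclicity of the trace gives

$$
\langle g_ug_v^{-1},\,g'_u(g'_v)^{-1}\rangle=\tfrac1n\operatorname{tr}\big(g_u^{-1}g'_u\,(g'_v)^{-1}g_v\big)=\langle h_u,h_v\rangle. \tag{8}
$$

So $\langle\Phi(g),\Phi(g')\rangle$ is the exponent in (1). The map $(g,g')\mapsto(g,h)$ preserves product Haar measure. Under (3), therefore, $g$ is Haar distributed and $h$ is independent of $g$ with law (1).

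Since $f$ is positive definite, there is a continuous map $F$ into a separable Hilbert space with $f(g^{-1}g')=\langle F(g),F(g')\rangle$. Theorem 1 gives

$$
\mathbb E_J[f]\ \ge\ \mathbb E\big|\mathbb E[F(g)\mid Y]\big|^2,\qquad Y_e=\sqrt{DJ_e}\,g_ug_v^{-1}+Z_e. \tag{9}
$$

We next identify the right side. Let $g^*$ be a draw from the posterior of $g$ given $Y$, conditionally independent of $g$. The right side of (9) equals $\mathbb E f(g^{-1}g^*)$. As $|\Phi|$ is constant, the posterior density of $g^*$ is proportional to $\exp\langle Y,\Phi(g^*)\rangle$. Given $(g,Y)$, the configuration $k=g^{-1}g^*$ therefore has density proportional to

$$
\exp\sum_{e=(u,v)}\big\langle DJ_eI+\sqrt{DJ_e}\;g_u^{-1}Z_eg_v,\ k_uk_v^{-1}\big\rangle .
$$

Multiplication on either side by an element of $G$ is an isometry of $\mathcal A$. Hence the matrices $g_u^{-1}Z_eg_v$ are again independent standard Gaussians. This is the model (5), so

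$$
q_J(f)=\mathbb E\big|\mathbb E[F(g)\mid Y]\big|^2\ge0. \tag{10}
$$

Equations (9) and (10), applied with $J'$, give $\mathbb E_{J'}[f]\ge q_{J'}(f)$.

Finally, let $Y'$ be the observation with couplings $J'$. An observation with couplings $J$ is obtained as $a_eY'_e+(1-a_e^2)^{1/2}Z'_e$, where $a_e=(J_e/J'_e)^{1/2}$, with $0/0=0$, and the $Z'_e$ are fresh standard Gaussians. Jensen's inequality and (10) give $q_{J'}(f)\ge q_J(f)$. ∎

The next lemma is a form of Schur orthogonality.

**Lemma 1.** *If $U$ is Haar distributed on $G$, then $\mathbb EU=0$ and $\mathbb E\langle U,A\rangle^2=|A|^2/D$ for all $A\in\mathcal A$.*

**Proof.** The matrix $\mathbb EU$ projects onto the vectors fixed by $G$, and so it vanishes by Assumption 1.

The operator $A\mapsto\mathbb E[\langle U,A\rangle U]$ on $\mathcal A$ is symmetric and has trace $\mathbb E|U|^2=1$. It commutes with left and right multiplication by $G$. Each of its eigenspaces $\mathcal I\ne0$ is therefore a two-sided ideal of $\mathcal A$, and so is $\mathcal I^\perp$. Thus $\mathcal I^\perp\mathcal I\subset\mathcal I\cap\mathcal I^\perp=0$.

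The span of $\mathcal I\,\mathbb R^n$ is a nonzero invariant subspace, so it equals $\mathbb R^n$. Hence $\mathcal I^\perp$ annihilates $\mathbb R^n$, and $\mathcal I=\mathcal A$. The operator is therefore $1/D$ times the identity. ∎

**Proof of Theorem 3.** The first inequality is Theorem 2. By (8), we may take $F(g)=g_xg_y^{-1}$ in (10).

For $e=(u,v)$ with $J_e>0$, put

$$
W_e=Y_e/\sqrt{DJ_e}=g_ug_v^{-1}+J_e^{-1/2}\,Z_e/\sqrt D .
$$

For a path $\gamma$ from $x$ to $y$, let $W_\gamma$ be the ordered product of the $W_e$ along $\gamma$. A factor is transposed when its edge is crossed against its orientation. Define the estimator $R=\int W_\gamma\,\nu(d\gamma)$.

No path repeats an edge, so $\mathbb E[R\mid g]=F(g)$. Since $|F|=1$ and $R$ is a function of $Y$,

$$
1=\mathbb E\langle R,F\rangle=\mathbb E\big\langle R,\mathbb E[F\mid Y]\big\rangle\le\big\{\mathbb E|R|^2\;q_J(x,y)\big\}^{1/2}. \tag{11}
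$$

To bound $\mathbb E|R|^2$, fix $g$ and two paths $\gamma,\gamma'$. The quantity $\langle W_\gamma,W_{\gamma'}\rangle$ is a polynomial of degree at most two in each of the independent variables $Z_e$. Its expectation thus depends only on their means and covariances. By Lemma 1, we may replace $Z_e/\sqrt D$ by $\varepsilon_eU_e$, where the $U_e$ are Haar distributed, the $\varepsilon_e$ are uniform signs, and all are independent.

Expanding the two products, we obtain

$$
\sum_{B\subset\gamma}\ \sum_{B'\subset\gamma'}\ \prod_{e\in B}\frac{\varepsilon_e}{\sqrt{J_e}}\ \prod_{e\in B'}\frac{\varepsilon_e}{\sqrt{J_e}}\ \langle P_B,P'_{B'}\rangle .
$$

Here $P_B$ and $P'_{B'}$ are elements of $G$ that do not depend on the signs. Averaging over the signs leaves only the terms with $B=B'\subset\gamma\cap\gamma'$, and each inner product is at most one. Hence

$$
\mathbb E\langle W_\gamma,W_{\gamma'}\rangle\le\sum_{B\subset\gamma\cap\gamma'}\ \prod_{e\in B}J_e^{-1}=\prod_{e\in\gamma\cap\gamma'}\big(1+J_e^{-1}\big).
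$$

So $\mathbb E|R|^2\le\mathcal E_J(\nu)$, and (11) completes the proof. ∎

**Proof of Theorem 4 and Corollary 1.** Merge all vertices outside $\Lambda$ into one vertex $o$, keeping the edges that meet $\Lambda$. If $h$ has law (1) on this finite graph, then $(h_o^{-1}h_u)_{u\in\Lambda}$ has the law with boundary spins $I$. Therefore $m_\Lambda(x)=c_J(x,o)$. This is nonnegative by Theorem 2, and at least $\operatorname{Cap}_J(x,\Lambda)$ by Theorem 3.

By compactness, the finite-volume measures have a subsequential weak limit as $\Lambda$ exhausts the graph. This limit is a Gibbs measure under which $\langle h_x,I\rangle$ has mean at least $\operatorname{Cap}_J(x)$. Under an invariant measure $h_x$ would be Haar distributed, and the mean would be zero by Lemma 1.

For the corollary, stop the paths of $\nu$ when they first leave $\Lambda$, and apply (7). ∎

**Proof of Proposition 1.** Let $\nu$ be the law of the walk of Section 4.2, started at $x$. Two independent walks can share an edge only immediately after a meeting. From each meeting, including the one at time zero, one of three things happens:

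- they take the same step, with probability $1/d$;
- they separate and meet later, with probability $\theta_d-1/d$;
- they separate forever, with probability $1-\theta_d$.

By the strong Markov property, they share at least $k$ edges with probability $\theta^k$, where $\theta=(1/d)/(1/d+1-\theta_d)$. Since $\theta/(1-\theta)=1/\{(1-\theta_d)d\}$, Corollary 1 with $C=1$ gives the result. ∎

For the last two proofs we use two results of Benjamini et al. (1998, Theorem 1.1 and Lemma 3.1). For a discrete process $\Gamma$, let $\mathrm{PRE}_\Gamma(k)$ be the supremum of $\mathbb P(\Gamma_{j+k}=a\mid\Gamma_0,\dots,\Gamma_j)$ over all $j$, $a$ and histories.

**(P1)** There is an integer-valued process $S$ with $S_0=0$, increments $\pm1$, and $\mathrm{PRE}_S(k)=O(k^{-3/4})$.

**(P2)** If $\sum_k\mathrm{PRE}_\Gamma(k)<\infty$, then $\#\{j:\Gamma_j=a_j\}$ has an exponential tail, uniformly over deterministic sequences $(a_j)$.

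Let $\Gamma=(S,\tilde S)$ consist of two independent copies of $S$. Define a self-avoiding path in $\mathbb Z^3$ that goes from $(j,\Gamma_j)$ to $(j+1,\Gamma_{j+1})$ by one step in each coordinate, in order. Call its law $\nu_3$. Let $N(\gamma,\gamma')$ be the number of sites of $\gamma$ within $\ell^\infty$ distance one of $\gamma'$.

**Lemma 2.** *There are $C_0<\infty$ and $\theta_0\in(0,1)$ such that $(\nu_3\otimes\nu_3)\{N\ge k\}\le C_0\theta_0^k$ for all $k$.*

**Proof.** The path has at most three sites with first coordinate $j$, each within distance one of $(j,\Gamma_j)$. If one of them is counted by $N$, then $|\Gamma_j-\Gamma'_j|_\infty\le4$. Hence

$$
N\le3\sum_{a\in\mathbb Z^2:\,|a|_\infty\le4}\#\{j:\Gamma_j=\Gamma'_j+a\}.
$$

By (P1), $\mathrm{PRE}_\Gamma(k)=O(k^{-3/2})$. Condition on $\Gamma'$, apply (P2) to each of the 81 terms, and take a union bound. ∎

**Proof of Theorem 5.** First consider two points that differ by $k\ge1$ in a single coordinate. Work in a three-dimensional sublattice in which they are $(0,0,0)$ and $(k,0,0)$, and put $L=\lfloor(k-1)/2\rfloor$.

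Follow a path drawn from $\nu_3$ up to $(L,\Gamma_L)$. Take one or two steps in the first coordinate to reach $(k-L,\Gamma_L)$. Then follow the mirror image of the first part backwards to $(k,0,0)$.

This path is self-avoiding and stays within distance $k/2$ of the segment between its endpoints. Two independent copies share at most $2N+2$ edges. By Lemma 2, (6) holds with constants that do not depend on $k$. Theorem 3 and (7) then give $1-c_J\le C'/J$ for this pair of points, with $C'$ universal, once $J$ exceeds a universal constant. Since $c_J\ge0$, the bound holds for all $J>0$ after enlarging $C'$.

In general, pass from $x$ to $y$ by changing one coordinate at a time. All the paths above then stay in the given box. The function

$$
\{1-c_J(u,v)\}^{1/2}=\big\{\tfrac12\mathbb E_J|h_u-h_v|^2\big\}^{1/2}
$$

satisfies the triangle inequality. Hence $1-c_J(x,y)\le d^2C'/J$. ∎

**Proof of Theorem 6.** Let $M$ be a large multiple of 8. For $v\in\mathbb Z^d$, let $Q(v)$ be the cube of side $5M/4$ centred at $Mv$. Call $v$ *good* if the configuration in $Q(v)$ has an open cluster $\mathcal C(v)$ that crosses the cube in all $d$ directions and contains every open path in the cube of diameter greater than $M/10$.

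The good sites stochastically dominate independent site percolation with a parameter $p_*(M)$ that tends to one as $M\to\infty$. This is Proposition 2.1 of Antal and Pisztora (1996), in the form used by Benjamini et al. (1998, Section 2). Couple the two processes so that every site retained by the site percolation is good. If $v$ and $v'$ are adjacent and good, then $\mathcal C(v)$ crosses the overlap of their cubes, and so it meets $\mathcal C(v')$.

Fix $M$ such that $p_*>\theta_0^{1/2}$, and let $K$ be the number of edges in a cube. Choose $J_0$ so that $t=1+1/J_0$ satisfies $t^K<\theta_0^{-1/2}$. By Lemma 2,

$$
\kappa=\iint(t^K/p_*)^{N(\gamma,\gamma')}\,\nu_3(d\gamma)\,\nu_3(d\gamma')<\infty .
$$

Capacity is monotone in the couplings. By Theorem 4, it therefore suffices to show that $\operatorname{Cap}_J(x)>0$ throughout the infinite cluster when $J_e=J_0\mathbf 1\{e\text{ is open}\}$.

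Regard $\nu_3$ as a law on paths in $\mathbb Z^3\times\{0\}^{d-3}$. Let $w_L(\gamma)=p_*^{-L}$ if the first $L$ sites of $\gamma$ are retained, and let $w_L(\gamma)=0$ otherwise. Put

$$
A_L=\int w_L\,d\nu_3,\qquad B_L=\iint w_L(\gamma)\,w_L(\gamma')\,t^{KN(\gamma,\gamma')}\,\nu_3(d\gamma)\,\nu_3(d\gamma').
$$

Two paths have at most $N$ sites in common, so $\mathbb EA_L=1$ and $\mathbb EB_L\le\kappa$. Interpret $A_L^2/B_L$ as zero when $A_L=0$. This ratio is at most one, and the Cauchy–Schwarz inequality gives $\mathbb E[A_L^2/B_L]\ge1/\kappa$. By the reverse Fatou lemma, $\limsup_LA_L^2/B_L>0$ with positive probability.

On this event the origin is good, and we fix a vertex $z\in\mathcal C(0)$. When $w_L(\gamma)>0$, the clusters $\mathcal C(v)$ of the first $L$ sites of $\gamma$ have connected union. Choose a self-avoiding open path in this union from $z$ to the last of these clusters, depending only on those $L$ sites and the configuration.

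Cubes overlap only when their indices are within $\ell^\infty$ distance one. So the open paths chosen for $\gamma$ and $\gamma'$ share at most $KN(\gamma,\gamma')$ edges. The image of $w_L\,d\nu_3/A_L$ therefore has energy at most $B_L/A_L^2$. For any fixed finite $\Lambda\ni z$, all these paths leave $\Lambda$ once $L$ is large. Hence

$$
\operatorname{Cap}_J(z)\ge\limsup_LA_L^2/B_L>0 .
$$

The event that some vertex has positive capacity is translation invariant, so by ergodicity it has probability one. Such a vertex $z$ lies in the infinite cluster, which is almost surely unique (Aizenman, Kesten and Newman, 1987).

Any other vertex $x$ of this cluster is joined to $z$ by an open path with some finite number $k$ of edges. For $\Lambda$ containing this path, prefix it to each path from $z$ and erase loops. This multiplies the energy by at most $t^k$. Thus $\operatorname{Cap}_J(x)\ge t^{-k}\operatorname{Cap}_J(z)>0$. ∎
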